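\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\h}{\mathfrak h}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The inverse spectral problem of the doubly periodic defocusing Davey--Stewartson II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We solve the inverse spectral problem for the Dirac operator of the defocusing Davey--Stewartson II equation on any flat two-torus, for all square integrable potentials. The solution is a norm preserving homeomorphism from $L^2$ onto $\ell^2$ which takes isospectral sets to tori and differs from the Fourier transform by a smoothing map. It follows that finite gap potentials are dense, and that all solutions are almost periodic and nearly linear for all times.
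\end{abstract}

\section{Introduction}
Let $\Gamma\subset\C$ be any lattice. On the torus $\T=\C/\Gamma$, with coordinate $x=x_1+ix_2$ and $\partial=\frac12(\partial_1-i\partial_2)$, the defocusing Davey--Stewartson II (DSII) equation reads
\begin{equation}\label{DS}
i\partial_tq+(\partial^2+\db^2)q+(G+\bar G)q=0,\qquad \db G=-2\partial|q|^2,\quad \int G=0 .
\end{equation}
Integrals over $\T$ are mean values, and $\|\cdot\|$ is the norm of $L^2=L^2(\T,\C)$. The linear problem attached to \eqref{DS} is the Dirac system
\begin{equation}\label{Dirac}
\db\psi_1=q\psi_2,\qquad \partial\psi_2=\bar q\psi_1 .
\end{equation}
On the plane, the scattering transform of \eqref{Dirac} is a norm preserving diffeomorphism of $L^2(\C)$, and all solutions of DSII scatter \cite{NRT}. On the torus, the place of the scattering data is taken by the \emph{spectral curve} $X(q)$. This is the set of $(\la,p)\in\C^2$ for which \eqref{Dirac} has a solution $e^{\la x+p\bar x}m(x)$ with $0\ne m\in L^4(\T,\C^2)$. The inverse problem asks which curves occur and which potentials share a given curve. We solve it for all $q\in L^2$ and deduce the long time behaviour of \eqref{DS}.

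Let $\Lambda$ be the lattice of those $n\in\C$ for which $e_n(x)=e^{nx-\bar n\bar x}$ is $\Gamma$-periodic. Put $\hat q(n)=\int q\bar e_n$, $\mathcal Fq=(\hat q(n))_{n\in\Lambda}$ and $\jb n=(1+|n|^2)^{1/2}$. Let $\h^s$ be the space of sequences with $\|z\|_s^2=\sum\jb n^{2s}|z_n|^2<\infty$, and let $H^s=\mathcal F^{-1}\h^s$. A map is called bounded if it takes bounded sets to bounded sets.

\begin{thm}\label{main}
There is a homeomorphism $\Phi:L^2\to\h^0$, $q\mapsto(z_n)_{n\in\Lambda}$, with the following properties, where $I_n:=|z_n|^2$.
\begin{itemize}
\item[(i)] $\|\Phi(q)\|_0=\|q\|$, and $\Phi$ maps $H^s$ homeomorphically onto $\h^s$ for every $s\ge0$.
\item[(ii)] $X(q)=X(\tilde q)$ if and only if $I_n(q)=I_n(\tilde q)$ for all $n$.
\item[(iii)] For $s>0$ and $0\le a<\min(s,\frac12)$, the maps $\Phi-\mathcal F:H^s\to\h^{s+a}$ and $\Phi^{-1}:\h^s\to H^s$ are bounded.
\end{itemize}
\end{thm}

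\noindent We call the $I_n$ actions. The number $\pi I_n$ is the area enclosed by the $n$-th real oval of $X(q)$. A potential is \emph{finite gap} if all but finitely many ovals are points.

\begin{cor}\label{inverse}
The actions define a bijection from $\{X(q)\,|\,q\in L^2\}$ onto the set $\ell^1_+$ of nonnegative summable sequences. Every isospectral set is a compact torus, with one circle for each $I_n>0$. A potential lies in $H^s$, $s\ge0$, if and only if $\sum\jb n^{2s}I_n<\infty$. Finite gap potentials are smooth and are dense in every $H^s$.
\end{cor}

\noindent On each of these tori, DSII acts by rotations.

\begin{thm}\label{flow}
There are continuous real functions $\omega_n$ on $\{I\in\ell^1_+\,|\,I_n>0\}$ with $|\omega_n(I)-2\Re n^2|\le8\sum_kI_k$ such that, for every smooth $q_0$, the solution of \eqref{DS} with $q(0)=q_0$ is global and is given by
\begin{equation}\label{St}
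q(t)=\Phi^{-1}\big((e^{i\omega_nt}z_n(q_0))_{n\in\Lambda}\big),\qquad\omega_n=\omega_n(I(q_0)).
\end{equation}
Here we set $\omega_n=2\Re n^2$ if $I_n=0$. Formula \eqref{St} defines a continuous flow on $H^s$ for every $s\ge0$.
\end{thm}

\noindent For rough data, the solution is understood to be \eqref{St}, the unique limit of smooth solutions.

\begin{cor}\label{longtime}
For $q_0\in H^s$, $s\ge0$, the solution is an almost periodic function $\R\to H^s$. If $s>0$ and $0\le a<\min(s,\frac12)$, then
\[
\sup_{t\in\R}\|q(t)\|_{H^s}+\sup_{t\in\R}\Big\|q(t)-\sum_{n\in\Lambda}\hat q_0(n)e^{i\omega_nt}e_n\Big\|_{H^{s+a}}\le C,
\]
with one constant $C$ for each bounded set of data in $H^s$.
\end{cor}

\begin{rem}
No smallness, genericity or arithmetic assumption is made. We do not prove that $\Phi$ is analytic or symplectic, and we do not claim that the range of $a$ is optimal.
\end{rem}

\noindent\emph{Outline of proofs:} The guiding idea is that of Kappeler, Schaad and Topalov \cite{KST}, who treat the defocusing NLS equation on the circle: if the linearizing map equals $\mathcal F$ up to a smoothing term, then the flow is nearly linear for all times. In their case the map was available from \cite{GK}. Here it has to be constructed, and the smoothing property is also what makes it onto. In Section 2 we show that $X(q)$ is generated by the graph of a holomorphic function on the complement of convex sets $K_n$. We find the asymptotics of these sets and prove that their areas determine them. In Section 3 we define the angles, prove injectivity by a maximum principle, and obtain surjectivity from the compactness of $\Phi-\mathcal F$.

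\medskip
\noindent\emph{Related work:} For DSII on the plane see \cite{Pe}, \cite{NRT}. On the torus, the published results for general data that we know of are local in time: see \cite{Go} for $H^s$ with $s>\frac12$, and \cite{LZ}. Finite gap solutions were constructed in \cite{Ma}. Spectral curves of Dirac operators are studied in \cite{Ta}, \cite{Sc}, and \cite{GS} treats the focusing equation perturbatively near a constant. The closest two-dimensional inverse theories are those of Krichever \cite{Kr} and of Feldman, Kn\"orrer and Trubowitz \cite{FKT}, which cover KP-II with analytic data. Corollary \ref{inverse} has a finite dimensional model in the work of Kenyon and Okounkov \cite{KO}, where Harnack curves are parametrized by the areas of the holes of their amoebas.

Several of our tools have precedents. The reduction in Theorem \ref{asym} follows the method of \cite{KM}, with a discrete substitute for an $L^4$ estimate of \cite{NRT}. Properness is derived from a Parseval identity as in \cite{GeK}. Surjectivity by an open and closed argument is in the spirit of \cite{KK}.

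\section{Preliminaries}
This section contains the direct spectral theory. For $q\in L^2$, let $S(q)$ be the set of $y=(\la,p,\varphi,b)\in\C^2\times H^1\times H^1$ with $\int\varphi=0$, $|b|\le1$ and
\begin{equation}\label{S}
\db\varphi+p=qb,\qquad(\partial+\la)b+b\,\partial\varphi=\bar q .
\end{equation}
With $F=\la x+p\bar x+\varphi$, these equations say that $\psi=(e^F,be^F)$ solves \eqref{Dirac}. By Trudinger's inequality $e^{|\varphi|}\in L^r$ for all $r<\infty$, which justifies the product and chain rules used below. Put $\nu=\la-\bar p$. The multipliers $e^{\la\gamma+p\bar\gamma}$, $\gamma\in\Gamma$, are all real if and only if $\nu\in\Lambda$. By \eqref{S},
\[
p=\int qb,\qquad|p|^2+\|\partial\varphi\|^2\le\|q\|^2,\qquad\|(\partial+\la)b\|\le2\|q\| .
\]
For the dynamics we will need the quantity
\[
E(y)=\la^2-p^2+\int\big((\partial\varphi)^2-(\db\varphi)^2-2q\,\db b\big).
\]
Convergence of elements $y$ always means weak convergence. The above bounds and Rellich's theorem give the following compactness property.
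\begin{itemize}
\item[(C)] If $q_j\rightharpoonup q$, $y_j\in S(q_j)$ and $(\la_j)$ is bounded, then a subsequence of $(y_j)$ converges to some $y\in S(q)$. If $q_j\to q$ in norm, then along it $\varphi_j\to\varphi$ in the norm of $H^1$, and $E(y_j)\to E(y)$.
\end{itemize}

\begin{lem}\label{infty}
Let $q_j\to q$ in $L^2$, $y_j\in S(q_j)$ and $\la_j\to\infty$. Then $p_j\to0$, $b_j\to0$ weak-$*$ in $L^\infty$, and
\[
E(y_j)=\la_j^2-2\bar\la_jp_j+2(\bar\la_j/\la_j)\|q\|^2+o(1).
\]
If $q_j=q\in H^1$, then $\la_jp_j\to\|q\|^2$. If $\inf_j\dist(\la_j,\Lambda)>0$, then $\|b_j\|\to0$.
\end{lem}
\begin{proof}
We may pass to subsequences. Choose $n_j\in\Lambda$ with $\la_j-n_j$ bounded. Then $(\la_j-n_j,p_j,\varphi_j,e_{n_j}b_j)\in S(\bar e_{n_j}q_j)$ and $\bar e_{n_j}q_j\rightharpoonup0$. By (C) these elements converge to some $(\la_\infty,0,0,b_\infty)$ with $(\partial+\la_\infty)b_\infty=0$. In particular $b_\infty=0$ unless $\la_\infty\in\Lambda$. Up to errors $o(1)$ in $L^2$,
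\[
b_j=\bar e_{n_j}b_\infty,\qquad\db\varphi_j=\bar e_{n_j}qb_\infty,\qquad\partial\varphi_j=-(n_j/\bar n_j)\bar e_{n_j}qb_\infty .
\]
By the Riemann--Lebesgue lemma, $\int(\partial\varphi_j)^2$ and $\int(\db\varphi_j)^2$ tend to $0$, while $b_j$ and $b_j\partial\varphi_j$ tend to $0$ weakly. Hence $(\partial+\la_j)b_j\rightharpoonup\bar q$. Pairing with $q\in H^1$ gives the claim on $\la_jp_j$. Finally, $\db-\bar\la_j$ is the product of $\partial+\la_j$ and a unimodular Fourier multiplier, whose symbol is $-\bar\la_j/\la_j+o(1)$ at each fixed frequency. Thus $\int q_j\db b_j=\bar\la_jp_j-(\bar\la_j/\la_j)\|q\|^2+o(1)$.
\end{proof}

If $\psi$ solves \eqref{Dirac}, so does $\psi^\dagger=(\bar\psi_2,\bar\psi_1)$. For $\beta\in\R$ we have $e^{i\beta}\psi+e^{-i\beta}\psi^\dagger=(w_\beta,\bar w_\beta)$, where $w_\beta$ solves
\begin{equation}\label{V}
\db w=q\bar w .
\end{equation}
For $y\in S(q)$,
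\begin{equation}\label{g}
w_\beta=e^{i\beta+F}(1+e^{-2i\beta}g),\qquad g=\bar\psi_2/\psi_1,\qquad|\db g|=|q|(1-|g|^2).
\end{equation}
The quotient $v=w'/w$ of two solutions of \eqref{V}, with $\log w\in H^1_{\rm loc}$, satisfies
\begin{equation}\label{quot}
\db v=q(\bar w/w)(\bar v-v).
\end{equation}
Both $1+e^{-2i\beta}g$ and $w'/w$ therefore satisfy the differential inequality of the next lemma.

\begin{lem}\label{log}
Let $v\in W^{1,1}_{\rm loc}(\C)$, $v\not\equiv0$, $\Re v\ge0$ and $|\db v|\le2|q||v|$. Then $\log v\in H^1_{\rm loc}$, and the $L^2$ norm of $\nabla\log v$ on unit discs is bounded in terms of $\|q\|$.
\end{lem}
\begin{proof}
The function $L_\delta=\log(v+\delta)$ satisfies $|\Im L_\delta|\le\pi/2$ and $|\db L_\delta|\le2|q|$. Subtracting a local Cauchy transform of $\db L_\delta$ leaves a holomorphic function whose imaginary part is bounded in $L^2$. So $\nabla L_\delta$ is bounded in $L^2_{\rm loc}$. As $\delta\downarrow0$, $L_\delta$ converges on a set of positive measure. By Poincar\'e's inequality it is bounded in $H^1_{\rm loc}$.
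\end{proof}

The next lemma replaces the argument principle. Let $\Gamma$ act on $(\R/2\pi\Z)^d$, $d\ge0$, by translations $\beta\mapsto\beta+\beta_\gamma$. Call $M(x,\beta)$ \emph{stationary} if $M(x+\gamma,\beta)=M(x,\beta+\beta_\gamma)$, and write $[M]$ for its mean over $\beta$ and a period cell.

\begin{lem}\label{sign}
Let $L=Ax+B\bar x+i\ell(\beta)+M(x,\beta)$ with $\ell$ real, and put $\eta=\Im L$. Assume that $M$ and $e^{i\eta}$ are stationary, that $[|M|^2+|\nabla_xM|^2]<\infty$, and that $|\db L|\le\kappa|\sin\eta|$ for some $\kappa\in L^2(\T)$. Then $|B|\le|A|$. If $|B|=|A|$, then for a.e.\ $\beta$ the function $\operatorname{sign}\sin\eta(\cdot,\beta)\in\{-1,0,1\}$ is a.e.\ constant.
\end{lem}
\begin{proof}
Let $\chi=(\sin^2+\delta^2)^{-1}$, with mean value $\chi_0$. The fields $\nabla\Re L$ and $\chi(\eta)\nabla\eta$ differ from $\nabla\Re(Ax+B\bar x)$ and $\chi_0\nabla\Im(Ax+B\bar x)$ by gradients of stationary functions. Such gradients have mean zero, and so does the Jacobian of two stationary functions. Hence
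\[
\big[\chi(\eta)(|\partial L|^2-|\db L|^2)\big]=\chi_0(|A|^2-|B|^2).
\]
We have $[\chi(\eta)|\db L|^2]\le\|\kappa\|^2$, and $\chi_0\to\infty$ as $\delta\to0$. This gives $|B|\le|A|$. In the case of equality, $[|\nabla\operatorname{arsinh}(\delta^{-1}\sin\eta)|^2]$ stays bounded. The function under the gradient tends to $-\infty$, $0$ or $+\infty$ according to the sign of $\sin\eta$. Fatou's lemma in $\beta$ and Poincar\'e's inequality on discs show that only one of these occurs.
\end{proof}

\noindent An $H^1$ function cannot jump over an interval. So if $d=0$ and $B=\bar A$, the periodic function $\eta$ satisfies
\begin{equation}\label{alt}
\eta\equiv k\pi\quad\text{or}\quad k\pi<\eta<(k+1)\pi\ \text{ a.e.},\qquad\text{for some }k\in\Z .
\end{equation}

\begin{lem}\label{comp}
If $y,y'\in S(q)$, then $|p-p'|\le|\la-\la'|$. If equality holds and $\nu\notin\Lambda$, then $y=y'$.
\end{lem}
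\begin{proof}
We have $w_\beta\equiv0$ for at most two $\beta$ mod $2\pi$. By \eqref{g} and Lemma \ref{log}, Lemma \ref{sign} applies to $L=\log w'_{\beta'}-\log w_\beta$. Here $A=\la'-\la$, $B=p'-p$, $\kappa=2|q|$, and $\gamma$ translates $(\beta,\beta')$ by $(\Im\nu\gamma,\Im\nu'\gamma)$. This proves the inequality.

Assume equality. Then $\Im(\bar w_\beta w'_{\beta'})$ does not change sign on $\C$, for a.e.\ and hence all $(\beta,\beta')$. It is odd under $\beta\mapsto\beta+\pi$, so for each $\beta'$ it vanishes identically for some $\beta$. Since $\nu\notin\Lambda$, no $w_\beta$ is trivial. By \eqref{quot}, $w'_{\beta'}/w_\beta$ is then a real constant. Thus $\psi'$ lies in the span of $\psi$ and $\psi^\dagger$. These have different multipliers, so $\psi'$ is a multiple of one of them. If it were a multiple of $\psi^\dagger$, then $|b|,|b'|\le1$ would give $|g|=1$. By \eqref{g}, $g$ would be constant and some $w_\beta$ trivial. Hence $\psi'$ is a multiple of $\psi$, and $y=y'$.
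\end{proof}

We turn to real multipliers. For $n\in\Lambda$ and $\alpha\in\R$ consider the problem
\begin{equation}\label{real}
\db\varphi+p=qb,\qquad b=\bar e_ne^{-i\vartheta},\qquad\vartheta=\alpha+2\Im\varphi,\qquad\int\varphi=0 .
\end{equation}
With $\la=n+\bar p$, a solution is an element of $S(q)$, and $w=e^{F+i\alpha/2}$ solves \eqref{V}.

\begin{lem}\label{oval}
(a) Problem \eqref{real} has a unique solution $y_n(\alpha)$. It is sequentially continuous in $(\alpha,q)$ for the weak topology of $L^2$. If $\alpha<\alpha'<\alpha+2\pi$, then $0<\vartheta'-\vartheta<2\pi$ a.e.

(b) The curve $\alpha\mapsto\la_n(\alpha)$ is either constant or injective on $\R/2\pi\Z$. We denote its image by $O_n$, and call $n$ \emph{closed} or \emph{open} accordingly.

(c) If $y\in S(q)$ and $\nu=n$, then $\la\in O_n$. If $n$ is open, then $y=y_n(\alpha)$ for some $\alpha$.
\end{lem}
\begin{proof}
(a) Let $\db^{-1}$ act on the mean zero part of a function. The map $\vartheta\mapsto\alpha+2\Im\db^{-1}(q\bar e_ne^{-i\vartheta})$ is continuous on $L^2(\T,\R)$, and its range is bounded in $H^1$. By Schauder's theorem it has a fixed point. For two solutions, \eqref{alt} applies to $L=\log w'-\log w$, and $\eta=(\vartheta'-\vartheta)/2$ has mean $(\alpha'-\alpha)/2$. This gives uniqueness and the ordering. Continuity follows from (C).

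(b) Suppose $\la_n(\alpha)=\la_n(\alpha')$ with $\alpha<\alpha'<\alpha+2\pi$. Then $v=w'/w$ is periodic and $\Im v>0$. Let $0\le r\le1$. By Lemma \ref{log}, $(1-r+rv)w$ is a positive multiple of the solution with parameter $\alpha+2\int\arg(1-r+rv)$, and this solution has the same $\la$. These parameters fill $[\alpha,\alpha']$. The same argument applies to $[\alpha',\alpha+2\pi]$.

(c) Now $g$ is periodic. By \eqref{g}, every nontrivial $w_\beta$ is a positive multiple of a function $w$ coming from \eqref{real}, with the given $\la$. If $n$ is open, all $w_\beta$ are therefore real multiples of a single $w$. So $\psi$ is a multiple of $(w,\bar w)$.
\end{proof}

Let $K_n$ be the convex hull of $O_n$. It lies in the disc $|\la-n|\le\|q\|$. Put
\[
d_n=\operatorname{diam}K_n,\quad I_n=\tfrac1\pi\operatorname{area}K_n,\quad K=\bigcup_nK_n,\quad\Omega=\C\setminus K,\quad D=\C\setminus\bigcup_{n\text{ open}}K_n .
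\]
By Lemma \ref{oval}(a), $K_n$ and $I_n$ are weakly sequentially continuous in $q$.

\begin{thm}\label{structure}
One has $O_n=\partial K_n$ and $\dist(K_n,K_m)\ge|n-m|/2$. Over each point $\la$ of $\Omega$ or of an open oval lies exactly one $y(\la)\in S(q)$. This defines a continuous map $y:\bar D\to S(q)$ which is holomorphic in $D$. The function $p(\la)$, extended by $\bar\la-\bar n$ on $K_n$, is $1$-Lipschitz on $\C$, and $K_n=\{\la\,|\,\la-\overline{p(\la)}=n\}$.
\end{thm}
\begin{proof}
For $y\in S(q)$ and $\la'\in O_n$, the inequality of Lemma \ref{comp} reads
\begin{equation}\label{half}
2\Re\big((\la-\la')\overline{(\nu-n)}\big)\ge|\nu-n|^2 .
\end{equation}
By convexity it extends to $\la'\in K_n$, and to $\la\in K_m$ with $\nu=m$. This gives the separation, so $\Omega$ is open and connected. Together with Lemma \ref{oval}(c), it shows that $\la\in\Omega$ if and only if $\nu\notin\Lambda$. Uniqueness follows from Lemmas \ref{comp} and \ref{oval}.

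For existence, first let $q$ be smooth. The set of $(\la,r)\in\C\times[0,1]$ with $\la\in\Omega(rq)$ is open and connected. The subset over which $S(rq)$ has an element is relatively closed by (C), and it contains the points with $r=0$. We show that it is open. At one of its points, $m=(e^\varphi,be^\varphi)$ is smooth. Each $\log w_\beta$ has bounded $\db$-derivative and is thus continuous. So no $w_\beta$ has a zero, which means $|m_1|>|m_2|$ everywhere. Consequently every periodic solution uniformly close to $m$, for nearby $(\la,p,r)$, gives an element of $S(rq)$. By uniqueness, the elliptic system for $m$, which has index zero, has a one-dimensional kernel. The Lyapunov--Schmidt reduction yields a scalar analytic function of $(\la,p,r)$ whose zeros give such solutions. By Lemma \ref{comp} it has at most one zero $p$ for each $(\la,r)$. By Rouch\'e's theorem it has exactly one, and this zero is holomorphic in $\la$.

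For $q\in L^2$, approximate by smooth potentials and use (C) and Vitali's theorem. The closed ovals are removable singularities of $y$. Continuity up to the open ovals follows from (C) and uniqueness. By (C), \eqref{half} and Lemma \ref{oval}(c), $\partial K_n\subset O_n$. For open $n$ both sets are Jordan curves, so they coincide. The Lipschitz bound is Lemma \ref{comp} together with the extended inequality \eqref{half}.
\end{proof}

The source of the smoothing is that distant ovals are nearly circles of radius $|\hat q(n)|$. Put
\[
\ep_n(f)=\Big(\sum_{k\in\Lambda}|\hat f(n+k)|^{4/3}\jb k^{-4/3}\Big)^{3/4},\qquad\ep_n=\ep_n(q).
\]
The discrete Hardy--Littlewood--Sobolev inequality gives $\|\ep(f)\|_{\ell^4}\le C\|f\|$. Hence, for a compact set $\mathcal C\subset L^2$,
\[
\tau(N):=N^{-1/2}+\sup_{q\in\mathcal C}\|\ep(q)\|_{\ell^4(|n|\ge N/2)}\longrightarrow0\qquad(N\to\infty).
\]

\begin{thm}\label{asym}
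Let $\mathcal C\subset L^2$ be compact and $s\ge0$. There are $N_0$ and $C$ such that, for $q\in\mathcal C\cap H^s$ and $|n|,N\ge N_0$, there are numbers $c_n',\xi_n\in\C$ with
\begin{gather}
|\la_n(\alpha)-c_n'-\bar\xi_ne^{i\alpha}|\le C\ep_n|\xi_n|,\qquad d_n\le C(|\hat q(n)|+\ep_n^2),\label{circle}\\
\sum_{|n|\ge N}\jb n^{2s}|\xi_n-\hat q(n)|^2\le C\tau(N)^2\|q\|_{H^s}^2 .\label{xi}
\end{gather}
\end{thm}
\begin{proof}
By Lemma \ref{infty}, $p=p_n(\alpha)$ is uniformly small for large $|n|$. The function $m=e^{\varphi+i\alpha/2}\in H^{1/2}$ solves $(\db+p)m=q\bar e_n\bar m$. Let $\mu=\int m$, and let $Tu$ be $(\db+p)^{-1}$ applied to the mean zero part of $q\bar e_n\bar u$. Then
\begin{equation}\label{LS}
m=\mu+Tm,\qquad p\mu=\int q\bar e_n\bar m .
\end{equation}
Let $f^\sharp$ have Fourier coefficients $|\hat f|$, let $J$ be the multiplier $\jb k^{-1}$, and put $T_fu=J(f^\sharp\bar e_n\bar u)$. The Fourier coefficients of $Tu$ are majorized by those of $CT_qu^\sharp$, and the $L^4$ norm respects majorization. By the Sobolev and Hausdorff--Young inequalities,
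\[
\|T_f\|_{L^4\to L^4}\le C\|f\|,\qquad\|T_f1\|_{L^4}\le\ep_n(f).
\]
Moreover, uniformly on $\mathcal C$,
\begin{equation}\label{T2}
\|T_q^2\|_{L^4\to L^4}\to0\qquad(n\to\infty).
\end{equation}
By density it suffices to check this for $T_{e_l}T_{e_{l'}}$. That operator is a frequency shift composed with the multiplier $\jb k^{-1}\jb{l-n-k}^{-1}$. The $\ell^4$ norm of this multiplier tends to zero and bounds the operator from $L^2$ to $L^4$.

Put $t_j(p)=\int q\bar e_n\overline{T^j1}$, so that $t_0=\hat q(n)$. For $j\ge1$, both $|t_j|$ and its Lipschitz constant in $p$ are at most $C^jM_j(q,\dots,q)$. Here, with $k_0=k_{j+1}=0$,
\[
M_j(f_0,\dots,f_j)=\sum_{k_1,\dots,k_j}\ \prod_{i=0}^j|\hat f_i(n+k_i+k_{i+1})|\prod_{i=1}^j\jb{k_i}^{-1}.
\]
H\"older's inequality gives $M_1\le\|f_0\|\ep_n(f_1)$ and, for $j\ge2$,
\[
M_j=\int f_1^\sharp\,\bar e_n\,\overline{T_{f_0}1}\;\overline{T_{f_2}\cdots T_{f_j}1}\le\ep_n(f_0)\,\|f_1\|\,\|T_{f_2}\cdots T_{f_{j-1}}\|\,\ep_n(f_j).
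\]
Suppose that all $f_i$ but one equal $q$. By \eqref{T2}, these bounds then decay in $j$ at any prescribed geometric rate once $|n|$ is large. So $A=\sum_{j\text{ odd}}t_j$ and $B=\sum_{j\text{ even}}t_j$ have Lipschitz constants $O(\ep_n)$. For even $j$, the alternating sum of the frequencies $n+k_i+k_{i+1}$ equals $n$. Hence $\jb n^s\le(j+1)^s\sum_i\jb{n+k_i+k_{i+1}}^s$, and with $f=J^{-s}q$ we get
\begin{equation}\label{B}
\jb n^s|B(p)-\hat q(n)|\le C\ep_n\big(\ep_n(f)+\ep_n\|f\|\big).
\end{equation}
Set $\xi_n=B(p_n(0))$. Then \eqref{xi} follows.

Iterating \eqref{LS}, and using that $T$ is antilinear, we find
\[
\mu\ne0,\qquad\|m/\mu-1\|_{L^4}\le C\ep_n,\qquad p=A(p)+(\bar\mu/\mu)B(p).
\]
Since $|\bar m/m-\bar\mu/\mu|\le2|m/\mu-1|$ and $\varphi=\db^{-1}(q\bar e_n\bar m/m)$, we have $\|\varphi\|_{L^4}\le C\ep_n$. As $\bar m/m=e^{-i\vartheta}$, this gives $\bar\mu/\mu=e^{-i\alpha}+O(\ep_n)$. Therefore
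\[
p_n(\alpha)=A(p_n(0))+e^{-i\alpha}\xi_n+O\big(\ep_n(|\xi_n|+d_n)\big).
\]
It follows that $d_n\le3|\xi_n|$ for large $|n|$. Together with \eqref{B} for $s=0$, this proves \eqref{circle}.
\end{proof}

\noindent In particular $d_n\le C\ep_n$ for large $|n|$, and $(d_n)\in\ell^2$ has uniformly small tails on $\mathcal C$.

\begin{cor}\label{Parseval}
For $q\in L^2$ one has $p(\la)=\frac1\pi\int_K\frac{d^2\la'}{\la-\la'}$ and $\sum_nI_n=\|q\|^2$.
\end{cor}
\begin{proof}
The Lipschitz function $p$ satisfies $\partial p/\partial\bar\la=1_K$, and $K$ has finite area. By Lemma \ref{infty}, and since $p$ is real affine on each $K_n$, $p\to0$ at infinity. This gives the formula. For $q\in H^1$ we have in the same way $\la p(\la)\to\|q\|^2$, so Stokes' theorem on large discs gives the identity. It extends to $L^2$ by the continuity of $I_n$ and the uniform smallness of the tails.
\end{proof}

\begin{thm}\label{curves}
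For $q,\tilde q\in L^2$ the following are equivalent: (a) $X(q)=X(\tilde q)$; (b) $K_n=\tilde K_n$ for all $n$; (c) $I_n=\tilde I_n$ for all $n$.
\end{thm}
\begin{proof}
Clearly (b) implies (c). Assume (c) and put
\[
v=\sum_nv_n,\qquad v_n(\la)=\frac2\pi\int_\C\log|\la-\la'|\,(1_{K_n}-1_{\tilde K_n})\,d^2\la' .
\]
We have $|v_n|\le CI_n^{1/2}$ everywhere, and $|v_n|\le CI_n/|\la-n|$ for $|\la-n|\ge2\|q\|+1$. So the series converges uniformly, $v\to0$ at infinity, and $\partial v/\partial\la=p-\tilde p$. Thus $\nabla v=2(\tilde\nu-\nu)$, where the maps $\nu(\la)=\la-\overline{p(\la)}$ and $\tilde\nu$ are monotone by Theorem \ref{structure}. Let $\la\in K_n$ and $\tilde\la\in\tilde K_n$. Since $\nu(\la)=n=\tilde\nu(\tilde\la)$, monotonicity shows that $v$ is nondecreasing along the segment from $\tilde\la$ to $\la$. As the areas agree, for $\delta>0$ we get
\[
-\int_\C|\nabla(v-\delta)_+|^2=4\sum_n\int_\C(v-\delta)_+(1_{K_n}-1_{\tilde K_n})\ge0 .
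\]
Hence $v\le0$, and $v=0$ by symmetry. So $p=\tilde p$, which gives (b).

Let $\Sigma$ be the graph of $p$ over $\bar D$. We claim that $X(q)$ is the union of the images of $\Sigma$ under the maps
\begin{equation}\label{sym}
(\la,p)\mapsto(\la+n,p-\bar n),\qquad(\la,p)\mapsto(\bar p+n,\bar\la-\bar n),\qquad n\in\Lambda .
\end{equation}
These maps preserve $X(q)$, which gives one inclusion. For the other, let $q$ be smooth and let $\psi$ be any Floquet solution. By the similarity principle \cite{Ve}, a nontrivial $w_\beta$ is locally the product of a holomorphic function and a continuous function without zeros. If $Z_\beta$ counts its zeros, then
\[
\Delta\log|w_\beta|=2\pi Z_\beta+4\Re\partial(q\bar w_\beta/w_\beta).
\]
The $\beta$-average of $\log|w_\beta|$ is $\log\max_i|\psi_i|$, which is linear plus periodic. The average of $q\bar w_\beta/w_\beta$ is periodic. So the average of $Z_\beta$ is a periodic measure of mean zero, and it vanishes. Zeros of positive index persist when $\beta$ varies, hence no nontrivial $w_\beta$ has a zero. Thus either $|\psi_1|\ne|\psi_2|$ everywhere, or $\psi$ is a multiple of $(w,\bar w)$ with $w$ zero free. In both cases a multiple of $\psi$ or $\psi^\dagger$ comes from $S(q)$.

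For $q\in L^2$, the system for $m$ is an analytic Fredholm family $W^{1,4/3}\to L^{4/3}$ of index zero, continuous in $q$. It is invertible at $(\la_0+n,p)$ if $\la_0,\bar p\notin\Lambda$ and $n$ is large. Indeed, $(\db+p)^{-1}q(\partial+\la_0+n)^{-1}\bar q$ is then small on $L^4$, by the proof of \eqref{T2}. By Hurwitz's theorem, each point of $X(q)$ is thus a limit of points of $X(q_j)$ for smooth $q_j\to q$. Now (C) proves the claim. With Corollary \ref{Parseval}, it shows that (b) implies (a).

Finally let $\Sigma^\circ$ be the graph over $\Omega$. By Lemma \ref{comp} it is disjoint from its other images under \eqref{sym}, and these form a locally finite family. So the images of $\Sigma^\circ$ are the components of $X(q)\cap\{\la-\bar p\notin\Lambda\}$. Among them, $\Sigma^\circ$ is the only one on which $\la$ is unbounded and $p\to0$ as $\la\to\infty$. Hence (a) implies (b).
\end{proof}

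\section{Proof of the main results}
We now construct the angles, prove Theorem \ref{main}, and then treat the flow. For open $n$, let $\chi_n$ be the conformal map of $\{|\zeta|>1\}$ onto $\C\setminus K_n$ with $\chi_n(\infty)=\infty$ and $\chi_n'(\infty)>0$. It extends to a homeomorphism of the boundaries. Let $\mathcal H$ be the space of continuous functions $u:\bar D\to\R$ which tend to $0$ at infinity and are imaginary parts of holomorphic functions in $D$.

\begin{lem}\label{flux}
Let $V\le0$ be the imaginary part of a holomorphic function in $D$. If $V$ is bounded and tends to $0$ at all but finitely many points of an open oval, then $V\equiv0$. In particular, an element of $\mathcal H$ which is constant on each open oval vanishes.
\end{lem}
\begin{proof}
For $r>1$ near $1$, the mean of $V\circ\chi_n$ over $|\zeta|=r$ does not depend on $r$. It tends to $0$ as $r\downarrow1$, so $V$ vanishes on an open set and hence on $D$. If $u\in\mathcal H$ is constant on each open oval and $\max u>0$, the maximum is attained on such an oval. Then $V=u-\max u$ gives a contradiction. The same holds for $-u$.
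\end{proof}

\begin{lem}\label{point}
The functions $\varphi(x,\la)$ and $b(x,\la)$ have representatives with the following properties for a.e.\ $x$. They are continuous on $\bar D$ and holomorphic in $D$, $|b|\le1$, and $\varphi(x,\la)\to0$ as $\la\to\infty$. On each open oval, $b=\bar e_ne^{-i\vartheta}$, and $\vartheta=\alpha+2\Im\varphi$ is strictly increasing in $\alpha$. Moreover, $\alpha$ increases counterclockwise along $O_n$.
\end{lem}
\begin{proof}
Let $k$ be the kernel of $\db^{-1}$, so that $k(x)=O(1/|x|)$, and put $\rho=|k|*|q|$. Then $|\varphi|\le\rho$, and $e^\rho\in L^r$ for all $r<\infty$ \cite[Lemma 7.13]{GT}. Hence $|k|*((1+|q|)e^\rho)$ is finite a.e. At such points define $\varphi$ and $m_2=be^\varphi$ by
\[
\varphi=k*(qb),\qquad m_2=\int m_2+\bar k*(\bar qe^\varphi-\la m_2).
\]
Continuity and holomorphy follow from Theorem \ref{structure} by dominated convergence. The decay follows from Lemma \ref{infty}. The relations for $b$ and $\vartheta$ hold for a.e.\ $x$ at a countable dense set of parameters, hence at all of them.

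If $n$ is open, $b(x,\cdot)$ thus maps $O_n$ homeomorphically onto the unit circle, and $|b|<1$ in $D$. For $r>1$ near $1$, the mean of $\log|b\circ\chi_n|$ over $|\zeta|=r$ is $\log r$ times the winding number of $b$. So the winding number is $-1$, which is the last claim.
\end{proof}

For open $n$, let $c_n$ be the centroid of $K_n$, and regard $\alpha$ as a function on $O_n$.

\begin{thm}\label{angles}
For $q\in L^2$ there are unique $u\in\mathcal H$ and $\theta_n\in\R/2\pi\Z$, $n$ open, such that
\begin{equation}\label{theta}
\alpha(\la)=\arg(\la-c_n)+\theta_n+u(\la)\pmod{2\pi},\qquad\la\in O_n .
\end{equation}
Put $z_n=\sqrt{I_n}\,e^{i\theta_n}$ for open $n$, and $z_n=0$ otherwise. Then $\Phi:q\mapsto(z_n)$ is continuous from $L^2$ to $\h^0$. For compact $\mathcal C\subset L^2$, $s\ge0$ and all large $N$,
\begin{equation}\label{key}
\sum_{|n|\ge N}\jb n^{2s}|z_n-\hat q(n)|^2\le C\tau(N)^2\|q\|^2_{H^s},\qquad q\in\mathcal C\cap H^s .
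\end{equation}
\end{thm}
\begin{proof}
Uniqueness follows from Lemma \ref{flux}. By Lemma \ref{point}, $(\alpha-\arg(\la-c_n))\circ\chi_n$ has a continuous real branch on the unit circle, with oscillation at most $2\pi$. Write it as $\sigma_n+a_n$, where $\sigma_n$ is its mean. For closed $n$ put $a_n=0$ and let $\chi_n$ be the constant map onto $K_n$.

By \eqref{circle}, for large $|n|$ the set $K_n$ lies between the discs of radii $(1\pm C\ep_n)|\xi_n|$ about $c'_n$. Thus $n$ is closed exactly when $\xi_n=0$. Otherwise $c_n=c'_n+O(\ep_n|\xi_n|)$, and
\begin{equation}\label{an}
\|a_n\|_\infty\le C\ep_n,\qquad\sqrt{I_n}\,e^{i\sigma_n}=\xi_n(1+O(\ep_n)).
\end{equation}

Let $\mathcal X$ be the Banach space of bounded sequences $f=(f_n)$ of continuous real functions of mean zero on the circle. For open $n$, let $P_nf_n$ be the bounded harmonic extension of $f_n$ to $|\zeta|>1$, composed with $\chi_n^{-1}$. For closed $n$ let $P_n=0$. Comparison with a disc gives $|\chi_n^{-1}(\la)|\ge\dist(\la,K_n)/d_n$, whence
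\begin{equation}\label{P}
|P_nf_n(\la)|\le C\|f_n\|_\infty\min\big(1,d_n/\dist(\la,K_n)\big).
\end{equation}
Define $Q$ on $\mathcal X$ by blocks: $Q_{nn}=0$, and for $m\ne n$, $Q_{nm}f_m$ is $(P_mf_m)\circ\chi_n$ minus its mean. By \eqref{P}, the interior gradient estimate and the separation of the $K_n$,
\[
\|Q_{nm}\|\le Cd_nd_m|n-m|^{-2},\qquad\|(Qf)_n\|_\infty\le Cd_n\|f\|_{\mathcal X}.
\]
So $Q$ is the norm limit of its finite truncations, uniformly on $\mathcal C$. Each block has a continuous kernel, hence $Q$ is compact. Each block is also norm continuous in $q$. This is clear where $n$ or $m$ is closed. Elsewhere it follows from Rad\'o's theorem \cite[Theorem 2.11]{Po}: if parametrized Jordan curves converge uniformly to a Jordan curve, their normalized conformal maps converge uniformly up to the boundary.

Suppose that $\|f_n\|_\infty\le C\ep_n$ for large $|n|$. Then $(d_n\|f_n\|_\infty)\in\ell^{4/3}$, while $(\jb n^{-1})\in\ell^4$. By \eqref{P}, $u=\sum P_nf_n$ converges uniformly on $\bar D$ and belongs to $\mathcal H$. For open $n$,
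\begin{equation}\label{rn}
u\circ\chi_n=f_n+(Qf)_n+r_n,\qquad|r_n|\le C\sum_{m\ne n}\frac{d_m\|f_m\|_\infty}{|n-m|},
\end{equation}
where $r_n$ is the mean of $\sum_{m\ne n}(P_mf_m)\circ\chi_n$.

This applies to any $f$ in the kernel of $1+Q$, and then $u=0$ by Lemma \ref{flux}. Hence $P_nf_n=-\sum_{m\ne n}P_mf_m$ extends harmonically over $K_n$, and it vanishes by Liouville's theorem. So $1+Q$ is invertible, with inverse continuous in $q$. Take $f=(1+Q)^{-1}a$. Then $\|f_n\|_\infty\le\|a_n\|_\infty+Cd_n\le C\ep_n$ for large $|n|$, and \eqref{theta} holds with $\theta_n=\sigma_n-r_n$. Splitting the sum in \eqref{rn} at $|m|=N/2$ gives $|r_n|\le C\tau(N)$ for $|n|\ge N$. With \eqref{an} and \eqref{xi} this proves \eqref{key}.

For continuity, let $q^j\to q$. The sequences $a^j$ are bounded in $\mathcal X$. For each $m$ which is open for $q$, we have $a^j_m\to a_m$ and $e^{i\sigma^j_m}\to e^{i\sigma_m}$. For the other $m$ we have $d^j_m\to0$. Hence $Q^ja^j\to Qa$. From $f=a-(1+Q)^{-1}Qa$ we get $f^j_m\to f_m$ for open $m$. The tails in \eqref{rn} are uniformly small, so $r^j_n\to r_n$ for open $n$. Thus each $z_n$ is continuous, and so is $\Phi$ by Corollary \ref{Parseval}.
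\end{proof}

\begin{thm}\label{inj}
The map $\Phi$ is injective.
\end{thm}
\begin{proof}
Let $\Phi(q)=\Phi(\tilde q)$. If no $n$ is open, then $q=\tilde q=0$ by Corollary \ref{Parseval}, so assume otherwise. By Theorem \ref{curves} the two potentials have the same $D$ and $p$. Fix $x$ as in Lemma \ref{point} for both. By Lemma \ref{infty} we may also assume that $b(x,\la_j)$ and $\tilde b(x,\la_j)$ tend to $0$ along some sequence $\la_j\to\infty$ in $D$. Put
\[
U=\tilde u-u+2\Im\big(\tilde\varphi(x,\cdot)-\varphi(x,\cdot)\big)\in\mathcal H .
\]
By \eqref{theta}, $\tilde b=be^{-iU}$ on $\partial D$. We claim that $U=0$.

Suppose $\kappa=\max U>0$. The maximum is attained at a point $\la_*$ of an open oval $O_n$. Set $B=b/b(\la_*)$, $\tilde B=\tilde b/\tilde b(\la_*)$ and
\[
V=\tfrac12(U-\kappa)+\arg(1-\tilde B)-\arg(1-B).
\]
Since $|B|,|\tilde B|<1$ in $D$, the function $V$ is bounded and is the imaginary part of a holomorphic function. Except at two points at most of each open oval, we can write $B=e^{i\sigma}$ and $\tilde B=e^{i\tilde\sigma}$ on $\partial D$ with $\sigma,\tilde\sigma\in(0,2\pi)$. There
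\[
V=\tfrac12(U-\kappa+\tilde\sigma-\sigma).
\]
This number is less than $\pi$. It lies in $\pi\Z$, because $\tilde B=Be^{-i(U-\kappa)}$. Hence it is nonpositive. Countable exceptional sets are negligible in the maximum principle for bounded harmonic functions \cite[Theorem 3.6.9]{Ra}, so $V\le0$ in $D$.

On $O_n$ the only exceptional point is $\la_*$, so $V$ is constant on $O_n\setminus\{\la_*\}$. Approach $\la_*$ from the side on which $\sigma\to0$. This shows that the constant is nonnegative, hence zero. Lemma \ref{flux} gives $V\equiv0$, contradicting $V(\la_j)\to-\kappa/2$. Thus $U\le0$, and $U=0$ by symmetry.

Now $\tilde\varphi(x,\cdot)-\varphi(x,\cdot)$ is holomorphic, vanishes at infinity, and has an imaginary part independent of $x$. So it is independent of $x$. It has mean zero in $x$, hence it vanishes. At a point of an open oval, \eqref{S} gives $\tilde q\tilde b=qb$, with $\tilde b=b$ unimodular. Hence $\tilde q=q$.
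\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The norm identity is Corollary \ref{Parseval}, and (ii) is Theorem \ref{curves}.

Suppose $\Phi(q_j)\to z$ in $\h^0$. A subsequence of $(q_j)$ converges weakly to some $q$, and $I_n(q)=|z_n|^2$ by weak continuity. Then $\|q\|=\|z\|_0=\lim\|q_j\|$, so the convergence is strong. Hence $\Phi$ is a homeomorphism of $L^2$ onto a closed subset of $\h^0$.

Let $s>0$. Balls of $H^s$ are relatively compact in $L^2$. By \eqref{key}, $\Phi-\mathcal F:H^s\to\h^s$ is therefore continuous and takes bounded sets to relatively compact sets. By Schauder's theorem on invariance of domain, an injective compact perturbation of the identity of a Banach space is an open map. So $\Phi(H^s)$ is open in $\h^s$.

Next let $q_j\in H^s$ and $\Phi(q_j)\to z$ in $\h^s$. Then $q_j\to q$ in $L^2$, and we apply \eqref{key} to $\mathcal C=\{q_j\}\cup\{q\}$. For a fixed large $N$ it gives
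\begin{equation}\label{back}
\|q_j\|_{H^s}\le\jb N^s\|q_j\|+\|\Phi(q_j)\|_s+\tfrac12\|q_j\|_{H^s}.
\end{equation}
Thus $(q_j)$ is bounded in $H^s$. By \eqref{key} again, its tails in $H^s$ are uniformly small, so $q_j\to q$ in $H^s$. Hence $\Phi(H^s)$ is also closed, and $\Phi:H^s\to\h^s$ is a homeomorphism. As $\Phi(L^2)$ is closed and contains $\h^1$, it equals $\h^0$. This proves (i).

For (iii), the preimage of a closed ball of $\h^s$ is compact in $L^2$. The argument for \eqref{back} shows that it is bounded in $H^s$. Now let $\mathcal C$ be a closed ball of $H^s$, and let $a<\sigma<\min(s,\frac12)$. The frequencies of $q$ above $N/4$ contribute $O(N^{-s})$ to $\tau(N)$. For $|n|\ge N/2$, the lower frequencies contribute $O(|n|^{-1}N^{1/2-\sigma})$ to $\ep_n$, by H\"older's inequality. Hence $\tau(N)\le CN^{-\sigma}$. Multiplying \eqref{key} by $N^{2a}$ and summing over dyadic $N$ completes the proof.
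\end{proof}

\begin{proof}[Proof of Corollary \ref{inverse}]
By Theorem \ref{main}, the isospectral sets are the preimages of the tori $\{|z_n|^2=I_n\text{ for all }n\}$, $I\in\ell^1_+$. Finite gap potentials are the preimages of finitely supported sequences. All claims follow from Theorem \ref{main}(i).
\end{proof}

It remains to determine the motion of the coordinates.

\begin{lem}\label{Lax}
Let $q(t)$ be a smooth solution of \eqref{DS}, and let $\alpha(t)$ solve
\begin{equation}\label{ode}
\dot\alpha=2\Re E\big(y_n(\alpha;q(t))\big).
\end{equation}
Then $\la_n(\alpha(t);q(t))$ is constant, and $|\dot\alpha-2\Re n^2|\le8\|q\|^2$. In particular all $K_n$ are conserved.
\end{lem}
\begin{proof}
We first note a consequence of \eqref{alt}. Let $L=\bar Bx+B\bar x+M$, with $M$ smooth and periodic and $\int\Im M=0$, solve $\db L=qb(\bar L-L)$. Applying \eqref{alt} to a small multiple of $L$ gives $\Im L=0$. So $L$ is constant and $B=0$. The linearization of \eqref{real} in $(\varphi,p)$ is Fredholm of index zero, and by this observation it is injective. Hence $y_n(\alpha;q(t))$ is smooth in $(\alpha,t)$.

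For a solution $w$ of \eqref{V}, put $W=i(\partial^2w+\db^2w+Gw-2q\db\bar w)$. Differentiating, and using $\partial\bar w=\bar qw$, we obtain the Lax identity
\[
\db W-q\bar W=i\big(\partial^2q+\db^2q+(G+\bar G)q\big)\bar w+i(\db G+2\partial|q|^2)w=(\partial_tq)\bar w .
\]
Take $w=e^{F+i\alpha/2}$ along \eqref{ode}. Then $\dot w-W$ solves \eqref{V}. Since $\bar w=bw$ and $qb=\db F$,
\[
W/w=i\big(\partial^2\varphi+\db^2\varphi+(\partial F)^2-(\db F)^2+G-2q\db b\big).
\]
This function is periodic with mean $iE$. By \eqref{quot} and \eqref{ode}, the observation applies to $L=(\dot w-W)/w$ with $B=\dot p$. So $\dot p=0$. Finally $q\db b=\db F\,(\db\bar F-\db F)$, whence
\[
\Re E=\Re\int(\db F-\db\bar F)^2=\Re n^2-4\Re\int(\db\Im\varphi)^2 .
\]
This gives the bound on $\dot\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
As $H^k$ is an algebra for $k\ge2$, smooth data have smooth local solutions, which persist as long as the $H^2$ norm is bounded. By Lemma \ref{Lax} and Theorem \ref{main}, they stay on a compact subset of $H^2$. So they are global.

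Call a continuous curve $q:\R\to L^2$ \emph{admissible} if its actions are constant and, for each $\la$ on an open oval, $\alpha(\la;q(t))$ solves \eqref{ode}. Smooth solutions are admissible. Let $q,\tilde q$ be admissible curves with the same actions. They have the same function $p$ and the same norm. By Theorem \ref{structure}, (C) and Lemma \ref{infty}, the function
\[
\la\mapsto2\Re\int_0^t\big(E(y(\la;\tilde q(t')))-E(y(\la;q(t')))\big)\,dt'
\]
belongs to $\mathcal H$. On $\partial D$ it equals the increment of $\tilde\alpha-\alpha$ over $[0,t]$. Comparing with \eqref{theta} and using Lemma \ref{flux}, we find that
\begin{equation}\label{diff}
\tilde\theta_n(t)-\tilde\theta_n(0)=\theta_n(t)-\theta_n(0)\qquad\text{for all open }n .
\end{equation}

Apply \eqref{diff} to a smooth solution and its time translates. It shows that $e^{i(\theta_n(t)-\theta_n(0))}$ is a continuous character of $\R$, hence equal to $e^{i\omega_nt}$ for some $\omega_n\in\R$. By \eqref{diff} again, $\omega_n$ depends only on $I$. The function $u\circ\chi_n=a_n+r_n$ is continuous and bounded on the isospectral torus. So $\omega_n=\lim_{t\to\infty}\alpha(t)/t$ by \eqref{theta}, and Lemma \ref{Lax} gives the stated bound.

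This defines $\omega_n$ for rapidly decreasing $I$. Let such sequences $I^j$ converge to $I$ in $\ell^1_+$. Along a subsequence, $\omega_n(I^j)$ has a limit $\omega_n$ whenever $I_n>0$. The smooth solutions starting at $\Phi^{-1}(\sqrt{I^j})$ then converge in $L^2$, locally uniformly in $t$, to $\Phi^{-1}((e^{i\omega_nt}\sqrt{I_n})_n)$. By (C) and the Arzel\`a--Ascoli theorem we may pass to the limit in \eqref{ode}, so this curve is admissible. By \eqref{diff}, the limits $\omega_n$ do not depend on the approximating sequence. Thus $\omega_n$ extends continuously to $\{I_n>0\}$. The continuity of the flow \eqref{St} on $H^s$ now follows from Theorem \ref{main}(i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{longtime}]
The curve $t\mapsto(e^{i\omega_nt}z_n)_n$ is a uniform limit of trigonometric polynomials in $\h^s$. Since $\Phi^{-1}$ is uniformly continuous on the compact closure of its range, $q(t)$ is almost periodic. For $s>0$, the uniform bound in $H^s$ follows from Theorem \ref{main}(iii). With $R=\Phi-\mathcal F$, formula \eqref{St} gives
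\[
\hat q(n,t)-e^{i\omega_nt}\hat q_0(n)=e^{i\omega_nt}R_n(q_0)-R_n(q(t)).
\]
By Theorem \ref{main}(iii), the right side is bounded in $\h^{s+a}$, uniformly in $t$ and on bounded sets of data.
\end{proof}

\end{document}
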